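# Mean Field Theory of Echo State Networks at Infinite Times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an echo state network with $N$ neurons, fixed Gaussian couplings, a single Gaussian input and no internal noise. Its mean field theory, due to Massar and Massar, predicts a fluctuating variance and a Lyapunov exponent $\lambda$. Whenever $\lambda\neq0$, we prove that the predicted statistics hold at all late times and from every initial state, with an accuracy that is uniform in time. If $\lambda<0$, all trajectories synchronize exponentially fast. If $\lambda>0$, the network is chaotic, and its infinite-time Lyapunov exponent tends to $\lambda$ as $N\to\infty$.

## I. Introduction

Large systems are often forced by a signal with very few components: a neural circuit by one stimulus, an ecosystem by the temperature, a reservoir computer by one time series. The main questions about them concern long times. Do they reach a statistically steady regime? Do they forget their initial state, or are they chaotic? Mean field theory answers these questions by first sending the size $N$ to infinity, whereas an actual network has a fixed size and runs indefinitely. We justify the exchange of the two limits in a basic example.

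The example is the echo state network [1]. Massar and Massar [2] reduced its dynamics to a recurrence for one variance and obtained a formula for the largest Lyapunov exponent. They assumed that the neurons are independent of each other and of the couplings. Similar theories had been given for autonomous networks [3] and for networks with independent noise on each neuron [4]. The approach of [2] was developed in [5, 6], and whole Lyapunov spectra have recently been calculated by mean field methods [7, 8].

The rigorous results known to us are of two kinds. Large deviations [9] and Gaussian conditioning [10–12] justify mean field equations over a limited number of steps, for an initial state independent of the couplings. Contraction arguments give sufficient conditions for synchronization [1, 13], but do not locate the transition to chaos.

Here we treat the single-input model of [2] as it stands, over infinite time and on both sides of the transition. The difficulty is that a late state depends on the couplings in an uncontrolled way, while the input supplies only one random number per step. We therefore consider all initial states at once. Over $T$ steps this costs a factor $e^{CNT}$ in a union bound, whereas one trajectory deviates with probability $e^{-cN}$. We make up the difference by showing that chaos turns the scalar input into many more than $T$ nearly independent trajectories.

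Several tools are borrowed. They are saturation by large inputs [13], the branching process behind iterated Gaussian kernels [14], a matrix concentration theorem [15], a Haagerup-type inequality [16], the separate treatment of nearly sparse vectors [17], and Nummelin's splitting [18]. The smoothed dynamics of Section V.D resembles the mean field equations of [19].

## II. Echo State Networks

Let $f=\tanh$, acting coordinatewise. The state $x_t\in[-1,1]^N$ and an infinitesimal perturbation $\delta_t$ evolve by

$$a_t=Wx_t+us_t,\qquad x_{t+1}=f(a_t),\qquad \delta_{t+1}=D_tW\delta_t,\qquad D_t=\operatorname{diag}f'(a_t).\tag{1}$$

The variables $W_{ij}\sim N(0,g^2/N)$, $u_i\sim N(0,1)$ and $s_t\sim N(0,\xi^2)$ are independent, with $g,\xi>0$.

We write $\langle y\rangle=N^{-1}\sum_i y_i$ and $|y|^2=\langle y^2\rangle$, and normalize inner products in the same way. For a diagonal matrix, $|D|$ is this norm of its diagonal. The operator norm is $\|\cdot\|$, and $z$ is a standard normal number. "With high probability" (w.h.p.) refers to $(W,u)$ as $N\to\infty$, all other parameters being fixed. We work on the event $\|W\|\le3g$, $|u|\le2$. Constants $C,c>0$ do not depend on $N$, nor on the parameter $L$ of Section V.

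The mean field equations of [2] are

$$\Sigma_t^2=g^2\sigma_t^2+s_t^2,\qquad \sigma_{t+1}^2=F(\Sigma_t^2),\qquad F(\Sigma^2)=\mathbb Ef(\Sigma z)^2,\tag{2}$$

with any $\sigma_0^2\in[0,1]$. The predicted exponent is

$$\lambda=\lim_{t\to\infty}\frac1{2t}\sum_{\tau<t}\log\Lambda(\Sigma_\tau^2),\qquad \Lambda(\Sigma^2)=g^2\,\mathbb Ef'(\Sigma z)^2.\tag{3}$$

Since $\Lambda(\Sigma^2)\asymp g^2/(1+\Sigma)$, we have $\lambda<0$ for large $\xi$ at fixed $g$, and $\lambda>0$ for large $g$ at fixed $\xi$.

**Theorem 1.** *Let $\lambda\ne0$, let $\varphi$ be bounded and Lipschitz, and let $\varepsilon>0$. There is a $t_0$, independent of $N$, such that w.h.p., for every $x_0$ and every $t\ge t_0$,*
$$\mathbb P_s\big(|\langle\varphi(a_t)\rangle-\mathbb E_z\varphi(\Sigma_tz)|>\varepsilon\big)\le\varepsilon .$$

Here $\mathbb P_s$ is the law of the input. With $\varphi=f^2$, the theorem says that the collective variable $|x_t|^2$ tracks $\sigma_t^2$. As $x_0$ may depend on $W$ and $u$, it also covers every stationary distribution of the network.

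**Theorem 2.** *Let $\varepsilon>0$.*

*(i) If $\lambda<0$, then w.h.p., for almost every input,*
$$\limsup_{t\to\infty}\frac1t\log\sup_{x_0\ne x_0'}\frac{|x_t-x_t'|}{|x_0-x_0'|}\le\lambda+\varepsilon .$$

*(ii) If $\lambda>0$, then w.h.p., for every $x_0$ and every $\delta_0\ne0$, for almost every input,*
$$\lambda-\varepsilon\le\liminf_{t\to\infty}\frac{\log|\delta_t|}t\le\limsup_{t\to\infty}\frac{\log|\delta_t|}t\le\lambda+\varepsilon .$$

In the proofs we freely replace $\varepsilon$ by a fixed multiple of itself.

## III. Mean field approximation over finite times

### A. Solution of the mean field equations

The map $\sigma^2\mapsto F(g^2\sigma^2+s^2)$ is increasing. Because $F(\Sigma^2)/\Sigma^2$ decreases, its Lipschitz constant in the variable $\log\sigma^2$ is at most $g^2/(g^2+s^2)$.

Let $\Sigma_t^-$ and $\Sigma_t^+$ be obtained by starting (2) at time $t-k$ from $\sigma^2=0$ and $\sigma^2=1$. They depend on $k+1$ inputs, they enclose $\Sigma_t$, and their difference tends to $0$ in probability as $k\to\infty$. If (2) holds up to errors $\Delta$, the squares are still enclosed up to $C_k\Delta$. The first $k$ steps, where no enclosure is available, will always contribute negligibly.

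The function $\Lambda$ is decreasing and Lipschitz, and $c/(1+|s_t|)\le\Lambda(\Sigma_t^2)\le g^2$. Hence the limit (3) exists almost surely and is deterministic. For $k$ large and $\varepsilon_1$ small, with probability tending to one as $T\to\infty$, all $t\le T$ satisfy

$$\sum_{\tau<t}\log\Lambda\big((\Sigma_\tau^+)^2\big)^{1/2}\ge\lambda t-\varepsilon T,\qquad 
\sum_{\tau<t}\log\Big(\Lambda\big((\Sigma_\tau^-)^2\big)^{1/2}+2\varepsilon_1\Big)\le\lambda t+\varepsilon T.\tag{4}$$

### B. Gaussian conditioning

Suppose $W$ has been revealed on an adaptively chosen subspace $V$. Its restriction to $V^\perp$ is then still an independent Gaussian matrix [10, 11].

A *computation* applies $W$ to a number of vectors that does not depend on $N$. Each of these *queries* may depend on $u$, on auxiliary standard Gaussian vectors $\zeta$, and on earlier answers. If $e_1,e_2,\dots$ is the Gram–Schmidt basis of the queries, then $We_j/g$, $u$ and the $\zeta$'s are independent standard Gaussian vectors. We call their linear combinations *Gaussian vectors*. The law of large numbers for their coordinates gives the following.

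**Lemma 1.** *In a fixed computation, the following hold up to errors that vanish in probability, uniformly over bounded linear combinations.*

- *The empirical joint law of Gaussian vectors, tested on a continuous function of polynomial growth, is the centred Gaussian law with the same Gram matrix.*
- *On the span of the queries, $W/g$ is an isometry with range orthogonal to $u$.*

If $(A,B)$ is a centred Gaussian pair and $\psi(A)$ decreases with $|A|$, then

$$\mathbb E\,\psi(A)B^2\le\mathbb E\psi(A)\;\mathbb EB^2,\tag{5}$$

because $\mathbb E[B^2\mid A]$ increases with $|A|$.

Put $f_v(y)=\mathbb Ef(y+\sqrt v\,z)$. Its derivative $f_v'$ is even, takes values in $(0,1]$ and decreases with $|y|$.

### C. Products of Jacobians

**Lemma 2.** *For every $\varepsilon_1>0$ there are $C$ and $r>0$, depending only on $g$ and $\varepsilon_1$, with the following property. Let $h_1,\dots,h_m$ be Gaussian vectors of a fixed computation, let $v_t\ge0$, and put $\kappa_t=g|f'_{v_t}(h_t)|$. Then w.h.p.*
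$$\|D_mW\cdots D_1W\|\le C\prod_t(\kappa_t+\varepsilon_1)$$
*for all diagonal $D_t$ with entries in $[0,1]$ and $|D_t-f'_{v_t}(h_t)|\le r$.*

The proof uses a theorem of Bandeira, Boedihardjo and van Handel [15]. Let $X=H_0+\sum_jz_jH_j$ be a self-adjoint $n\times n$ matrix, with independent standard normal $z_j$. Let $X_{\rm free}$ be obtained by replacing the $z_j$ with free semicircular variables. Put $\sigma(X)^2=\|\sum_{j\ge1}H_j^2\|$, and let $v(X)^2$ be the norm of the covariance matrix of the entries. With probability at least $1-e^{-\tau^2}$, the spectrum of $X$ lies within
$$C\big[\sqrt{\sigma(X)v(X)}\,(\log n)^{3/4}+v(X)\tau\big]$$
of the spectrum of $X_{\rm free}$.

*Proof.* By cutting the product into blocks, it suffices to prove the bound with $C=1$ for one large length $m=K$.

Let $P$ project onto the span of the queries, and let $\tilde W$ be an independent copy of $W$. The matrix $W'=WP^\perp+\tilde WP$ has the law of $W$ and is independent of the computation. With $J_t=D_tW'\cdots D_1W'$,

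$$D_KW\cdots D_1W=J_K+\sum_{t=1}^K(D_KW\cdots D_{t+1}W)\,D_t(W-\tilde W)P\;J_{t-1}.\tag{6}$$

*The finite rank factors.* Once the $\tilde We_j/g$ are counted among the $\zeta$'s, the range of $(W-\tilde W)P$ consists of Gaussian vectors. Put $D^0_t=f'_{v_t}(h_t)$. For a Gaussian vector $y$, Lemma 1, inequality (5) and Hölder's inequality give
$$g|D_t^0y|\le(\kappa_t+o(1))|y|,\qquad |(D_t-D_t^0)y|\le2\sqrt r\,|y|.$$
After finitely many more queries, $WD_t^0y$ is again a Gaussian vector. The factor in front of $J_{t-1}$ therefore has norm at most $6\prod_{\tau\ge t}(\kappa_\tau+o(1))+C^K\sqrt r$.

*The products $J_t$.* First fix the $D_t$, and put $\alpha_t=g|D_t|+\varepsilon_1/4$. Let $X$ be the block bidiagonal matrix with identities on the diagonal and $-D_tW'/\alpha_t$ below it. The blocks of $X^{-1}$ are the normalized partial products.

Write the semicircular variables as $l_{ij}+l_{ij}^*$, with free creation operators $l_{ij}$, and let $E_{ij}$ be the matrix units. Then $W'_{\rm free}=\mathsf L+\mathsf R^*$, where
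$$\mathsf L=\frac g{\sqrt N}\sum E_{ij}\otimes l_{ij},\qquad \mathsf R=\frac g{\sqrt N}\sum E_{ji}\otimes l_{ij}.$$
For diagonal $D$ we have $\mathsf L^*D\mathsf L=\mathsf R^*D\mathsf R=g^2\langle D\rangle$ and $\mathsf R^*D\mathsf L=g^2D/N$. Expand a partial product, as in [16]. Up to $O(1/N)$, only the words in which every $\mathsf L$ precedes every $\mathsf R^*$ remain. There are at most $K+1$ of them, and each has norm at most $C\prod\alpha_t$. Hence $\|X_{\rm free}^{-1}\|\le C(K+1)^2$, with $C$ independent of $K$.

Apply the theorem above to the self-adjoint dilation of $X$, for which $\sigma=O(1)$ and $v=O(N^{-1/2})$. With probability $1-e^{-cN}$, where $c=c(g,K,\varepsilon_1)$, it gives
$$\|J_t\|\le C(K+1)^2\prod_{\tau\le t}\alpha_\tau .$$

An allowed $D_t$ differs from $D_t^0$ by more than $\sqrt r$ in at most $rN$ entries. The allowed sequences thus have a net of mesh $\sqrt r$ in operator norm and of size $e^{CKNr\log(1/r)}$. For small $r$ a union bound applies.

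Now (6) is at most $C(K+1)^3\prod(\kappa_t+\varepsilon_1/2)+C^K\sqrt r$. Since $\kappa_t\le g$, it remains to take $K$ large and then $r$ small. ∎

### D. Large inputs

**Lemma 3.** *There is an $M_0$ such that w.h.p. any $j$ consecutive inputs in $[M_0,M_0+1]$ map the cube to a set of diameter at most $C2^{-j}$.*

*Proof.* The difference of two trajectories is multiplied at each step by $DW$, where $D$ holds the secant slopes of $f$. Fix $\vartheta>0$. By Chebyshev's inequality, if $M_0$ is large, all but $\vartheta N$ of these slopes are below $\vartheta$. A union bound over submatrices shows that every $\vartheta N\times\vartheta N$ submatrix of $W$ has norm at most $Cg\sqrt{\vartheta\log(1/\vartheta)}$. For small $\vartheta$, two consecutive steps therefore satisfy $\|D'WDW\|\le1/4$. ∎

## IV. The synchronized phase

Let $\lambda<0$. Apply $j$ inputs in $[M_0,M_0+1]$, and call the next time $0$. Let $h_t$ be the potentials of the trajectory started from $x=0$ just before these inputs. By Lemma 1 they follow (2). With $v_t=0$ we have $\kappa_t^2=\Lambda(|h_t|^2)+o(1)$.

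The terms of the second sum in (4) have negative mean. With probability $1-\varepsilon$, their partial sums are bounded above by a constant. For $j$ large, Lemmas 2 and 3 then show by induction on $t\le T$ that every trajectory satisfies
$$|a_t-h_t|\le C2^{-j}\prod_{\tau<t}(\kappa_\tau+\varepsilon_1)\le\min(r,\varepsilon).$$
Indeed, the secant slopes between $a_t$ and $h_t$ lie within $|a_t-h_t|$ of $f'(h_t)$. Applying Lemma 2 to the slopes between two arbitrary trajectories, we find that $|x_t-x'_t|\le Ce^{\lambda t+\varepsilon T}|x_0-x_0'|$.

This holds w.h.p. for each fixed input sequence of the kind just described. By Fubini's theorem, w.h.p. it holds for all input sequences outside a set of probability $C\varepsilon$.

Now take a block of $T$ steps, with $T$ large. With probability $1-\varepsilon$, a string of $j$ such inputs ends within the first $\varepsilon T$ steps. We apply the above after the first one. Using the block that ends at time $t$ gives Theorem 1 for $\lambda<0$.

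The Lipschitz constant of a block is at most $e^{(\lambda+C\varepsilon)T}$ with probability $1-C\varepsilon$, and at most $(3g)^T$ always. Blocks are independent given $(W,u)$, so the law of large numbers gives Theorem 2(i).

## V. Mean field theory in the chaotic phase

From now on $\lambda>0$. This implies $g>1$.

### A. A tree of inputs

Let $L$ be a large integer, and let $B,k_0,b$ be constants chosen below. A *special word* is a string of independent inputs in five parts:

1. $BL$ inputs uniform in $[M_0,M_0+1]$;
2. $k_0$ inputs uniform in $[1,2]$;
3. one input uniform in $[1,2]$;
4. $L$ inputs uniform in $[0,s_*]$;
5. $k_1=\lceil2\log_bL\rceil$ inputs uniform in $[1,2]$.

We group these words into trees. Parts 1, 3 and 4 are common to the whole tree. In part 2 each input takes the $R=\lceil e^{c_0L}\rceil$ values $1+(j+\tau)/R$, $0\le j<R$. In part 5 it takes the $b$ values $1+(j+\tau)/b$, $0\le j<b$. The offsets $\tau$ are uniform in $[0,1]$, one for each time.

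A random leaf of a random tree has the law of a special word. There are $\mathcal N=R^{k_0}b^{k_1}$ leaves. For $b\ge3$ and large $L$, there are at most $2\mathcal N/b$ other nodes.

**Lemma 4.** *There are $s_*,c_0,A_1>0$, depending only on $g$, such that the following holds for any $B,k_0,b$ and all large $L$. Start any tree from $x=0$. Then w.h.p. the Gram matrix of the states at the leaves is at least $e^{-A_1L}I$.*

*Proof.* By Lemma 1 we may replace the potentials by jointly Gaussian variables $a=y+us$. The $y$'s are independent of $u$, and their covariance is $g^2$ times the Gram matrix of the states.

*Parts 2 and 3.* Two different branches receive, at some time, inputs at least $1/R$ apart. Their potentials are then at least $1/R$ apart in $L^2$. For Gaussian pairs of bounded variance, $\|f(a)-f(a')\|_2\ge c\|a-a'\|_2$. So in part 3 we have $\|y-y'\|_2\ge c^{k_0}/R$. There the two potentials have the same component along $u$, of size at least $1$. Their correlation $Q_0$ therefore satisfies $|Q_0|\le1-c(k_0)R^{-2}$.

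*Part 4.* Expand $f(\Sigma z)=\sum_{j\ge1}c_j(\Sigma)H_j(z)$ in orthonormal Hermite polynomials. The correlation matrix of the branches obeys
$$Q_{t+1}=\sum_{j\ge0}C_j\circ Q_t^{\circ j},$$
where $\circ$ is the entrywise product. Each $C_j$ is positive semidefinite of rank one. Its diagonal entries are $s^2/\Sigma_{t+1}^2$ for $j=0$ and $g^2c_j(\Sigma_t)^2/\Sigma_{t+1}^2$ for $j\geq1$. On each branch these numbers form an offspring distribution, as in [14].

Since $g>1$, the $\Sigma_t$ stay in a compact subset of $(0,\infty)$. Since $f$ is nonlinear, $\sum jc_j^2>\sum c_j^2$. For small $s_*$ the mean offspring is therefore at least $e^{4c_0}$, for some $c_0>0$. The second moments are bounded.

Composing the $L$ steps gives $Q_L=\sum_j\tilde C_j\circ Q_0^{\circ j}$. By Schur's product theorem, each $\tilde C_j$ is positive semidefinite. Its diagonal entries are the probabilities that the corresponding branching process has size $j$ after $L$ generations. By the Paley–Zygmund inequality, this size exceeds $j_*=e^{4c_0L}/2$ with probability at least $C^{-L}$.

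Discard the terms with $j<j_*$. The remaining matrix has diagonal entries at least $C^{-L}$. By Cauchy–Schwarz, its other entries are at most $\exp(-c(k_0)j_*/R^2)$, and their sum is negligible. Hence $Q_L\ge C^{-L}I/2$. Keeping only the first Hermite coefficient, we see that the covariance of the next $y$'s is at least $c\,C^{-L}I$.

*Part 5.* Suppose that the $y$'s at some level have covariance at least $wI$. Given $u$, project the state $f(y+us_l)$ on the linear functions of the $y$'s. The result is $y\,f_v'(us_l)$, where $v$ is the variance of $y$.

The $b$ functions $u\mapsto f_v'(us_l)$ decay at different exponential rates, so they are linearly independent. By compactness, their Gram matrix is at least $c(b)I$. By Schur's theorem, the Gram matrix of all the children is at least $c(b)wI$. The $k_1$ levels thus lose only a power of $L$. ∎

Put $d=e^{-A_1L/2}/4$. By Lemma 3 we can choose $B$ so that every initial state leads, at each leaf, to within $d^3$ of the state $x^{\rm ref}$ of Lemma 4. It follows that, for every initial state and every subspace $V$,

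$$\text{at most }2\dim V\text{ leaves have a state within }d\text{ of }V.\tag{7}$$

Indeed, for $m$ such leaves, the squared distances of the $x^{\rm ref}$ from $V$ add up to at most $4d^2m$. By Lemma 4 they add up to at least $16d^2(m-\dim V)$.

The Gaussian density of a string of inputs is at least $e^{-A_2L}$ times the density of a special word. For large $L$, the constant $A_2$ does not depend on $k_0$ or $b$. Put $T=\lceil e^{3A_2L}\rceil$.

Cut time into segments of the length of a special word. Following [18], we may regard each segment as being drawn from the special law with probability $e^{-A_2L}$, independently. A special word then occurs within $\sqrt T$ steps with probability tending to one as $L\to\infty$.

Let $\operatorname{med}(y)$ be the median of the numbers $|y_i|$.

**Proposition.** *Fix $\varepsilon$, $\varphi$, a constant $C_1$ and a large $k$. For suitable $k_0,b$ and large $L$, the following holds w.h.p. Start from any state and any perturbation of norm one. Apply a special word, call the next time $0$, and continue with Gaussian inputs. Then, with probability at least $1-\varepsilon$:*

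*(a) For $k<t\le T$ there is a number $\hat\Sigma_t$ within $\varepsilon$ of $[\Sigma_t^-,\Sigma_t^+]$ such that $|\langle\varphi(a_t)\rangle-\mathbb E\varphi(\hat\Sigma_tz)|\le\varepsilon$.*

*(b) For $t\le T$, we have $\log|\delta_t|\le\lambda t+\varepsilon T$.*

*(c) If $|\delta_0|\ge e^{-\sqrt T}$ and $\operatorname{med}(W\delta_0)\ge T^{-C_1}|\delta_0|$, then $\log|\delta_t|\ge\lambda t-\varepsilon T$ for $t\le T$.*

Theorem 1 for $\lambda>0$ follows from (a), applied after the first special word in the block of $T$ steps ending at time $t$.

### B. Following one leaf

Fix a tree, and append the same inputs $s_0,\dots,s_T$ to all its leaves. The number of nodes is polynomial in $T$.

We first discretize. An *approximation* consists of an initial state, an initial perturbation and, for each node, a list of at most $e^{-T}N$ neurons. At the listed neurons, the entry of $D_t$ is replaced by a prescribed number in $[0,1]$.

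There is a set of $e^{CNT}$ approximations, independent of $(W,u)$, such that every initial condition is followed to within $e^{-T}$ at every node by one of them. Here $C$ depends only on $g$. To see this, take nets of mesh $e^{-C_3T}$ for the initial state and perturbation, with $C_3\gg C_2\gg1$. The true and approximate $D_t$ then differ by more than $e^{-C_2T}$ in at most $e^{-T}N$ entries. List these entries with their rounded true values. For large $L$, the lists add at most $N$ to the logarithm of the count.

Fix an approximation. Suppose that $W$ has been revealed on a subspace $V_0$ that contains the states and perturbations at all nodes preceding the leaves. Call a leaf *free* if its state $x_0$ is at distance at least $d$ from $V_0$. We define a *run* from a free leaf. It depends on a small number $\eta=T^{-A_3}$.

At time $t$, the matrix $W$ has been revealed on a subspace $V_t$, with projection $P_t$. Write
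$$a_t=U_t+G_t,\qquad W\delta_t=w_t+\Gamma_t,\qquad U_t=WP_tx_t+us_t,\qquad w_t=WP_t\delta_t .$$
Given what has been revealed, the coordinate pairs of $(G_t,\Gamma_t)$ are independent, identically distributed, centred and Gaussian. Denote their variances by $v_t,\gamma_t$ and their covariance by $c_t$. Put $\rho_t=|w_t|+\sqrt{\gamma_t}$.

At time $0$ we modify this decomposition. Originally $G=\sqrt vZ$, with $Z$ standard and $v\ge g^2d^2$. Take a new standard Gaussian vector $\zeta$ and put
$$v_0=d^4,\qquad\omega^2=v_0/v,\qquad G_0=\sqrt{v_0}\,\big(\omega Z+\sqrt{1-\omega^2}\,\zeta\big),\qquad U_0=a_0-G_0 .$$
Then $G-G_0$ is independent of $G_0$. Reveal it, and move the conditional mean of $\Gamma_0$ into $w_0$. Since $|Z|\le3$, and w.h.p. $|\zeta|\le2$, we have $\rho_0\le C|\delta_0|$ and

$$|U_0-h_0|\le Cv_0^{3/4},\qquad h_0:=Wx^{\rm ref}+us_0-\sqrt{v_0}\,\zeta .\tag{8}$$

Thus $U_0$ is much closer than $\sqrt{v_0}$ to a vector that does not involve the initial state.

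Step $t$ of the run has three stages.

1. Let $S_t$ consist of the listed neurons and those with $|w_{t,i}|>|w_t|/\eta$. It has at most $2\eta^2N$ elements. Reveal $(G_t,\Gamma_t)$ on $S_t$.
2. Let $m,m'$ be the conditional means of $x_{t+1},\delta_{t+1}$. Put $V_{t+1}=V_t+\operatorname{span}(x_t,\delta_t,m,m')$.
3. Reveal the rest of $(G_t,\Gamma_t)$, and then $W$ on $V_{t+1}$.

Put $\tilde x=(x_{t+1}-m)/\sqrt{v_t}$ and $\tilde\delta=(\delta_{t+1}-m')/\rho_t$. Let $d_t$ be the distance of $\delta_t$ from $V_t+\mathbb Rx_t$. The step *succeeds* if:

- **(S1)** $|P_{t+1}\tilde x|\le\eta$, $|P_{t+1}\tilde\delta|\le\eta$, and the Gram matrix of $\tilde x,\tilde\delta$ is within $\eta$ of its conditional mean.
- **(S2)** $|\Gamma_t1_{S_t}|\le2\eta\sqrt{\gamma_t}$, and the averages $\langle\varphi(a_t)\rangle$, $\langle f'(a_t)^2\rangle$ are within $\eta$ of their means given $U_t,v_t$.
- **(S3)** If $t\ge1$, then $d_{t+1}\ge g\,(|D_t1_{S_t^c}|-\eta)\,d_t$.

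The space $V_{t+1}$ has bounded dimension and is fixed before stage 3. At that point $\tilde x$ and $\tilde\delta$ have independent centred coordinates, with sub-Gaussian constant $C/\eta$. The inequalities of Hoeffding and Bernstein therefore control (S1) and (S2).

For (S3), write $\Gamma_t=\beta G_t+gd_tZ'$, with $Z'$ standard and independent of $G_t$. Condition on $G_t$ and on $Z'1_{S_t}$. This fixes $V_{t+1}+\mathbb Rx_{t+1}$, and $\delta_{t+1}$ equals a known vector plus $gd_tD_t1_{S_t^c}Z'$. By convexity and symmetry, the known vector can only increase the expected distance from that subspace. Gaussian concentration gives (S3).

Consequently, whatever was revealed before it, a run fails at some step with probability at most $e^{-c\eta^6N}$ for large $N$. It enlarges the revealed space by at most $4(T+1)$ dimensions.

**Lemma 5.** *There is a set of admissible sequences $(s_0,\dots,s_T)$, of probability at least $1-\varepsilon$, and there is an $A_3$ independent of $k_0$, with the following property for large $L$. For each admissible sequence, w.h.p., every successful run from a free leaf satisfies (a), (b) and (c).*

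We prove (a) in Section V.D, and (b) and (c) in Section VI. The constants in those arguments do not depend on $k_0$. The arguments have enough slack to absorb the discretization error $e^{-T}$.

### C. Proof of the Proposition

Let $n=\lceil CT\eta^{-6}\rceil$ with $C$ large. Fix an approximation and an ordered list of $n$ leaves. Run these leaves one after another, each starting from the space revealed so far. The probability that all $n$ are free and fail is at most $e^{-c\eta^6nN}$.

There are $e^{CNT}$ approximations, and the number of lists does not depend on $N$. So w.h.p. no approximation has such a list.

Take $b\ge10/\varepsilon$, and take $k_0$ so large that $R^{k_0}\ge LnT$. This is possible because $nT\le e^{CL}$ with $C$ independent of $k_0$. During the $n$ runs, the revealed space has dimension at most $4\mathcal N/b+4n(T+1)$. By (7), fewer than $\varepsilon\mathcal N$ leaves are ever not free.

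Suppose that, for some initial condition, more than $\varepsilon\mathcal N$ leaves violated (a), (b) or (c). Pass to its approximation. We could then choose $n$ violating leaves in succession, each free when chosen. By Lemma 5, all their runs would fail, which has been excluded.

Thus, for each tree and each admissible sequence, w.h.p. every initial condition has at most $\varepsilon\mathcal N$ violating leaves. Fubini's theorem and Markov's inequality give the Proposition. ∎

### D. A successful run follows mean field theory

Let $\hat v_t$ be $v_t$ rounded to a multiple of $\eta$. Starting from the $h_0$ of (8), define
$$h_{t+1}=Wf_{\hat v_t}(h_t)+us_{t+1}.$$
There are finitely many leaves, vectors $\zeta$ and rounded sequences. All these $h_t$ therefore belong to one computation, which does not involve the initial state. Lemmas 1 and 2 apply to all of them at once, with $\kappa_t=g|f'_{\hat v_t}(h_t)|$.

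The rest of the argument is deterministic. We absorb the errors of Lemma 1 in $\eta$, and $o(1)$ now refers to $L\to\infty$.

Outside $S_t$ we have $m=f_{v_t}(U_t)$. Hence (S1) gives

$$U_{t+1}-h_{t+1}=W\big(\tilde D_t(U_t-h_t)+O(\eta)\big).\tag{9}$$

The secant slopes $\tilde D_t$ lie in $[0,1]$ and within $|U_t-h_t|$ of $f_{\hat v_t}'(h_t)$.

We show by induction that $|U_t-h_t|\le\Delta:=v_0^{1/7}$ for all $t\le T$. Note that $\Delta$ is a negative power of $T$. Assume the bound up to the current time, and assume that all $|s_t|\le\log T$.

*The variance.* Put $\hat\Sigma_t^2=|h_t|^2+v_t$. For fixed $\Sigma$ and $0\le v\le\Sigma^2$, let $h\sim N(0,\Sigma^2-v)$ and $\kappa^2(v)=g^2\mathbb Ef_v'(h)^2$. Then $\kappa^2(0)=\Lambda(\Sigma^2)$. The heat equation for $f_v$ gives

$$g^2\big(F(\Sigma^2)-\mathbb Ef_v(h)^2\big)=\int_0^v\kappa^2(v')\,dv',\qquad \frac{d\kappa^2}{dv}=-g^2\mathbb Ef_v''(h)^2.\tag{10}$$

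The function $y\mapsto v^{-1}\operatorname{Var}f(y+\sqrt vz)$ is bounded and Lipschitz, uniformly in $v\le g^2$. So (S1), Lemma 1 and (10), taken at $\Sigma=\hat\Sigma_t$, yield

$$\frac{v_{t+1}}{v_t}=\frac1{v_t}\int_0^{v_t}\kappa^2(v')\,dv'+O(\Delta),\qquad \hat\Sigma_{t+1}^2=g^2F(\hat\Sigma_t^2)+s_{t+1}^2+O(\Delta).\tag{11}$$

Together with (S2) and Section III.A, the second equation gives (a), once the induction is complete.

*Contraction.* Call a step *moderate* if $t>k$ and $1/M\le|s_t|\le M$. At a moderate step, $\hat\Sigma_t$ lies in a compact subset of $(0,\infty)$. There $d\kappa^2/dv\ge-C$ for all $v$, and $d\kappa^2/dv\le-c$ for $v\le\hat\Sigma_t^2/2$. At every step, $\kappa^2(v)$ is decreasing and at least $c(1+|s_t|)^{-2}$.

Put $\ell_t=\log\Lambda((\Sigma_t^+)^2)$ at moderate steps, and $\ell_t=\log[c(1+|s_t|)^{-2}]$ otherwise. Since $\lambda>0$, its mean $\bar\ell$ is positive when $k$ and $M$ are large. Let $I_t$ indicate the moderate steps. By (11),

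$$\log\frac{v_{t+1}}{v_t}\ge\ell_t-Cv_tI_t-o(1),\qquad \log\frac{v_{t+1}}{v_t}\ge\log\kappa_t^2+cv_tI_t-o(1).\tag{12}$$

Combine these with weights $\theta$ and $1-\theta$, where $\theta\le1/7$ and $\theta C\le(1-\theta)c$. The terms in $v_tI_t$ can then be dropped. Sum over an interval and use $v_t\le g^2$ to get

$$\prod_{t_1\le t<t_2}(\kappa_t+\varepsilon_1)^2\le\Big(\frac{g^2}{v_{t_1}}\Big)^{7/6}\exp\Big(-\sum_{t_1\le t<t_2}\chi_t\Big),\tag{13}$$

where
$$\chi_t=\frac{\theta}{1-\theta}\Big(\ell_t-\frac{\bar\ell}2\Big)-2\log\big(1+C\varepsilon_1(1+|s_t|)\big).$$
For small $\varepsilon_1$, the mean of $\chi_t$ is positive.

We call the inputs *admissible* if:

- (4) holds, $|s_0|\le C$, and all $|s_t|\le\log T$;
- the sums of $\chi_t$ and of $\ell_t-\bar\ell/2$ over every interval are at least $-C\log T$;
- the sums of $\chi_t$ over intervals starting at $0$ are at least $-C$.

The two sequences have positive mean, finite range of dependence and exponential moments. By Chernoff's bound, the inputs are admissible with probability at least $1-\varepsilon$ when $C$ is large.

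While $v_t$ is below a small constant, the first inequality of (12) shows that $\log v_t$ gains at least $\ell_t-\bar\ell/2$ per step. In any single step it loses at most $C\log\log T$. Hence $v_t\ge T^{-C}$ throughout.

Now solve (9), using Lemma 2, (8) and (13). This gives
$$|U_{t+1}-h_{t+1}|\le Cv_0^{3/4-7/12}+\eta T^C=Cv_0^{1/6}+\eta T^C.$$
The right side is below $\Delta$ when $A_3$ and $L$ are large. This closes the induction and proves (a).

## VI. Stability

We continue with a successful run, and write $\Lambda_t=\Lambda(\hat\Sigma_t^2)$.

### A. Upper bound

Gaussian integration by parts gives $m'=f'_{v_t}(U_t)w_t+c_tf''_{v_t}(U_t)$ outside $S_t$. By (S1) and (S2),
$$w_{t+1}=W\big(\tilde D_tw_t+c_tf''_{\hat v_t}(h_t)+O(\Delta\rho_t)\big).$$
Here $\tilde D_t$ equals $f'_{v_t}(U_t)$ outside $S_t$ and $D_t$ on $S_t$. It is within $C\Delta$ of $f'_{\hat v_t}(h_t)$.

Consider a block of $K$ steps starting at $t_1$, with $K$ fixed. Write $w_t=p_t+y_t$, where $y_{t_1}=0$ and
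$$y_{t+1}=W\big(f'_{\hat v_t}(h_t)y_t+c_tf''_{\hat v_t}(h_t)\big).$$
After finitely many more queries, $y_t$ is a Gaussian vector for all values of the $c_t$.

Since $\rho_{t+1}\le C\rho_t$, Hölder's inequality gives $p_{t+1}=W\tilde D_tp_t+o(\rho_{t_1})$. By Lemma 2,
$$|p_t|\le C\rho_{t_1}\prod_{t_1\le\tau<t}(\kappa_\tau+\varepsilon_1)+o(\rho_{t_1}).$$

Consider the vector $f'(h_t+G_t)(y_t+\Gamma_t)$. Up to $o(\rho_{t_1})$, its conditional mean has norm $|y_{t+1}|/g$. By (S1) and Minkowski's inequality, the square root of its average conditional variance is at least $\sqrt{\gamma_{t+1}}/g-|p_t|-o(\rho_{t_1})$.

Its second moment is controlled by Lemma 1 and (5). For $\nu_t^2=|y_t|^2+\gamma_t$ we obtain
$$\nu_{t+1}\le\Lambda_t^{1/2}\nu_t+g|p_t|+o(\rho_{t_1}).$$
As $\kappa_t^2\le\Lambda_t+o(1)$, it follows that
$$\rho_{t_1+K}\le CK\rho_{t_1}\prod_{t_1\le t<t_1+K}\big(\Lambda_t^{1/2}+\tfrac32\varepsilon_1\big),$$
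with $C$ independent of $K$.

Choose $K$ with $CK\le e^{\varepsilon K}$, multiply over the blocks, and use (4). Since $|\delta_{t+1}|\le C\rho_t$ and $\rho_0\le e^{CL}$, this proves (b).

### B. Lower bound

We use a standard fact twice. Suppose that a family of real analytic functions $\psi$ depends continuously, with all derivatives, on a parameter in a compact set, and that none vanishes identically. On a fixed bounded interval their orders of vanishing are then uniformly bounded, and

$$\operatorname{Leb}\{|\psi|\le\alpha\}\le C\alpha^c.\tag{14}$$

The functions $1$, $f(y)$, $f'(y)$ and $yf'(y)$ are linearly independent. Apply (14) to their normalized combinations, looking at an interval of length $\sqrt{v_0}$. Split $\Gamma_0$ into a multiple of $G_0$ and an independent part. For some constant $p$, every real $\beta$ and every neuron with $|U_{0,i}|\le C$, we find
$$\operatorname{Var}\big[f'(a_{0,i})(w_{0,i}+\Gamma_{0,i})-\beta f(a_{0,i})\big]\ge cv_0^p\,(w_{0,i}^2+\gamma_0+\beta^2).$$

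Nine tenths of the neurons have bounded $U_{0,i}$ and lie outside $S_0$. Also $|\Gamma_0|\le C\sqrt{\gamma_0}$. Under the hypothesis of (c), at least a fifth of all neurons therefore have these two properties and also satisfy $w_{0,i}^2+\gamma_0\ge cT^{-2C_1}|\delta_0|^2$. By (S1),
$$d_1^2\ge\min_\beta\Big[cv_0^p\big(T^{-2C_1}|\delta_0|^2+\beta^2\big)-C\eta\big(\rho_0^2+\beta^2\big)\Big]\ge T^{-C}|\delta_0|^2,$$
provided $A_3$ is large.

By (S2) and (S3), $d_{t+1}\ge(1-o(1))\Lambda_t^{1/2}d_t$ for $t\ge1$. Since $|\delta_t|\ge d_t$, inequality (4) gives (c). This completes the proof of Lemma 5.

### C. Rare contractions

The Proposition says nothing about a small fraction of the blocks. We must exclude that these contract perturbations enough to change the exponent.

**Lemma 6.** *W.h.p., for every $x$ and every $\delta\ne0$, the vector $\delta'=f'(Wx+us)\,W\delta$ satisfies*
$$|\delta'|\ge e^{-C(1+|s|)}\operatorname{med}(W\delta),\qquad \mathbb P_s\big(\operatorname{med}(W\delta')\le\alpha|\delta'|\big)\le C\alpha^c\quad\text{for all }\alpha>0 .$$

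*Proof.* The first bound holds because three quarters of the potentials are at most $C(1+|s|)$ in modulus.

For the second we use two observations. If $\operatorname{med}(y)\le\alpha$ and $|y-y'|\le\alpha$, then $N/3$ entries of $y'$ are at most $4\alpha$ in modulus. And if $y_0$ is fixed and $Z$ is standard,

$$\mathbb P\big(N/3\text{ entries of }y_0+\varsigma Z\text{ are at most }\alpha\text{ in modulus}\big)\le2^N(\alpha/\varsigma)^{N/3}.\tag{15}$$

Call $y$ *spread* if $\vartheta N$ of its entries have modulus at least $\vartheta|y|$. Unit vectors that are not spread have a $2\vartheta$-net of size $e^{CN\vartheta\log(1/\vartheta)}$. For a small constant $\vartheta$, (15) shows that w.h.p. they all satisfy $\operatorname{med}(Wy)\ge\vartheta$.

Let $\alpha<\vartheta$, and call $s$ *bad* if $\operatorname{med}(W\delta')\le\alpha|\delta'|$. At a bad $s$, the vector $\delta'$ is spread. It suffices to bound the Lebesgue measure of the bad set by $C\alpha^c$ in every unit interval.

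Fix a bad point $\bar s$ in the interval. Let $y$ be the corresponding $\delta'$, normalized to have norm one. At $s=\bar s+\tau$, the vector $\delta'$ is proportional to $y(\tau)$, where
$$y_i(\tau)=y_i\,(\cosh u_i\tau+\beta_i\sinh u_i\tau)^{-2},\qquad\beta_i=f\big((Wx)_i+u_i\bar s\big)\in[-1,1].$$
At a bad point, $y(\tau)$ is spread. One of its $\vartheta N$ large entries has bounded $y_i$ and $u_i$, so $|y(\tau)|\le C$.

We claim that, for every subspace $V$ of dimension at most $15$,

$$\operatorname{Leb}\{\tau\in[-1,1]:\operatorname{dist}(y(\tau),V)\le\varsigma\}\le C\varsigma^c.\tag{16}$$

Among the neurons with $|y_i|\ge\vartheta$, form $cN$ disjoint groups of $16$. Do this so that, within each group, the $|u_i|$ lie in $[c,1/c]$ and are at least $c$ apart. This is possible because the empirical law of $u$ is close to Gaussian.

On each group choose a unit linear functional that annihilates $V$, and apply it to $y(\tau)$. The result is a combination of $16$ functions of $\tau$, with coefficient norm at least $\vartheta$. These functions have different exponential rates as $\tau\to\infty$, so they are linearly independent and (14) applies. By Markov's inequality, outside a set of measure $C\varsigma^c$, half of the groups give values above $C\varsigma$. This proves (16).

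Suppose the bad set had measure greater than $C\alpha^{c/64}$. By (16) we could choose bad points $\tau_1,\dots,\tau_{16}$ such that each $y(\tau_j)$ is at distance at least $\alpha^{1/64}$ from the span of the previous ones. The smallest singular value of these vectors is then at least $c\alpha^{1/4}$.

Round $y_i$ and $\beta_i$ to mesh $\alpha e^{-C|u_i|}$, and the $\tau_j$ to mesh $\alpha/N$. This moves each $y(\tau_j)$ by at most $C\alpha$. Given $u$, it leaves at most $(C/\alpha)^{3N}$ possibilities.

For each possibility, apply (15) successively to the $16$ images under $W$, with $\varsigma=c\alpha^{1/4}$. All of them have $N/3$ entries below $C\alpha$ with probability at most $(C\alpha^4)^N$. The union bound gives $(C\alpha)^N$. Its sum over small dyadic $\alpha$ tends to zero. ∎

### D. Proof of Theorem 2(ii)

Cut time into blocks of length $T$, and condition on the past at the start of a block. We count time from there. With probability $1-o(1)$, a special word begins after time $1$ and ends before time $\sqrt T$. We apply the Proposition to the first such word.

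By (b), $\log(|\delta_T|/|\delta_0|)\le(\lambda+C\varepsilon)T$ with probability $1-C\varepsilon$. It is always at most $T\log3g$. The martingale law of large numbers gives the upper bound.

For the lower bound put $\mu_t=\operatorname{med}(W\delta_t)$. Since $W$ is almost surely invertible, Lemma 6 shows that $\mu_t>0$ almost surely for $t\ge1$. It also shows that the negative part of $\log(\mu_{t+1}/\mu_t)$ has a bounded conditional second moment. Hence the negative part of $Y=\log(\mu_T/\mu_0)$ has conditional second moment at most $CT^2$.

Choose $C_1$ large. By Lemma 6, with probability $1-o(1)$, we have $\mu_t\ge T^{-C_1}|\delta_t|$ and $|s_t|\le\log T$ throughout the block after its first step. On this event, each step reduces $\mu_t$ by at most a power of $T$. So the loss before the special word is at most $e^{o(T)}$, and the hypotheses of (c) hold at its end.

It follows that $Y\ge(\lambda-C\varepsilon)T$ with probability $1-C\varepsilon$. By Cauchy–Schwarz, $\min(Y,\lambda T)$ has conditional mean at least $(\lambda-C\sqrt\varepsilon)T$, and its conditional variance is bounded.

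Apply the martingale law of large numbers again, and use $|\delta_t|\ge c\mu_t$. This gives the lower bound along multiples of $T$. The inequality $|\delta_{t+1}|\le3g|\delta_t|$ extends both bounds to all times. ∎

## VII. Conclusion

For an echo state network with one Gaussian input and no internal noise, the mean field recurrence of [2] describes every initial state at all late times, provided $\lambda\ne0$. The sign of $\lambda$ decides the behaviour of large networks. When it is negative, almost every input synchronizes all initial states. When it is positive, every perturbation grows exponentially, at a rate that tends to $\lambda$.

Several questions remain open. We say nothing about the critical case $\lambda=0$. For $\lambda<0$ we prove that the exponent is at most $\lambda+\varepsilon$, but not the matching lower bound. The proof also relies on rare strings of large inputs. It therefore gives no useful value of $t_0$, and it does not cover bounded inputs or the autonomous network.

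## References

1. H. Jaeger, GMD Report 148 (2001).
2. M. Massar and S. Massar, Phys. Rev. E **87**, 042809 (2013); arXiv:1210.8260.
3. H. Sompolinsky, A. Crisanti and H. J. Sommers, Phys. Rev. Lett. **61**, 259 (1988).
4. L. Molgedey, J. Schuchhardt and H. G. Schuster, Phys. Rev. Lett. **69**, 3717 (1992).
5. G. Wainrib and M. N. Galtier, *A local echo state property through the largest Lyapunov exponent*, arXiv:1402.1619.
6. T. Haruna and K. Nakajima, *Optimal short-term memory before the edge of chaos in driven random recurrent networks*, arXiv:1912.11213.
7. D. G. Clark, *Lyapunov spectrum of random neural networks*, arXiv:2610.12426.
8. H. A. Wang and W. P. Dai, *Full Lyapunov spectra of random neural networks, Part I*, arXiv:2610.14922.
9. O. Moynot and M. Samuelides, Probab. Theory Relat. Fields **123**, 41 (2002).
10. E. Bolthausen, Commun. Math. Phys. **325**, 333 (2014).
11. M. Bayati and A. Montanari, IEEE Trans. Inf. Theory **57**, 764 (2011).
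12. G. Reeves, *Dimension-free bounds for generalized first-order methods via Gaussian coupling*, arXiv:2508.10782.
13. G. Manjunath and H. Jaeger, Neural Comput. **25**, 671 (2013).
14. T. Liang and H. Tran-Bach, *Mehler's formula, branching process, and compositional kernels of deep neural networks*, arXiv:2004.04767.
15. A. S. Bandeira, M. T. Boedihardjo and R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math. **234**, 419 (2023).
16. T. Kemp and R. Speicher, J. Funct. Anal. **251**, 141 (2007).
17. M. Rudelson and R. Vershynin, Adv. Math. **218**, 600 (2008).
18. E. Nummelin, Z. Wahrsch. Verw. Gebiete **43**, 309 (1978).
19. M. Mézard and J. Sakellariou, J. Stat. Mech. L07001 (2011).
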